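\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6in,9in},centering]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\h}{\mathbb{H}^{3}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The density of states on the hyperbolic space]{Continuity of the density of states\\ for invariant random potentials\\ on the hyperbolic three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrated density of states of $-\Delta+V$ on $\h$ is continuous for \emph{every} random potential $V$ whose law is invariant under isometries and whose local $L^2$ norms are bounded. No independence, mixing or regularity of the law is required. This settles on $\h$ the counterpart of a problem of Simon, which Bourgain and Klein solved for bounded potentials on $\mathbb{R}^N$, $N\le3$. For bounded potentials the modulus of continuity depends only on the bound and on the energy range. As an application, on closed hyperbolic three-manifolds of large injectivity radius a short energy interval contains only a small number of eigenvalues per unit volume, uniformly in the potential. The proof compares a lower and an upper bound for the kernel of the operator twisted by large non-unitary representations of $\mathrm{PSL}_2(\C)$.
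\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a random potential on $\mathbb{R}^N$ with translation invariant law. The density of states measure $\nu$ of $-\Delta+V$ counts energy levels per unit volume, and it has an atom at $\lambda$ exactly when $\lambda$ is an eigenvalue with positive probability. To exclude such atoms is Problem~14 in Simon's list \cite{Si}. For $N=1$, and for operators on $\mathbb{Z}^N$, this had been done by Craig and Simon \cite{CS1,CS2}. In the continuum and for $N\ge2$, Wegner estimates apply to potentials built from independent and sufficiently regular random variables, see \cite{CHK}. The result for arbitrary bounded potentials is due to Bourgain and Klein \cite{BK}, who proved for $N\le 3$ that
\begin{equation}\label{BKbound}
\nu(I)\le C\Big(\log\frac1{|I|}\Big)^{-\kappa_N}
\end{equation}
for short intervals $I$ in a bounded energy range. The special case of periodic potentials had been treated forty years earlier by Thomas \cite{Th}, by means of a complex quasimomentum.

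The same question makes sense on the hyperbolic space, where neither method applies. The argument of \cite{BK} works in large boxes, whose boundary is negligible, while in $\h$ the boundary of a region is always at least comparable to its volume. The argument of \cite{Th} needs Floquet theory and a linear phase, and neither is available.

For \emph{discrete} operators on non-amenable graphs there is the monotone labelling method of Bordenave, Sen and Vir\'ag \cite{BSV}. Bordenave \cite{Bo} has recently used it to extend the Craig--Simon theorem to many indicable groups, and Nachmias \cite{Na} to exclude eigenfunctions on regular tilings of the hyperbolic plane. In \cite{Bo} the study of operators on manifolds is proposed as a further problem, the first difficulty being that the relevant von Neumann algebra is not finite. See also \cite{HLMSU} for comments on how little is known about Schr\"odinger operators on hyperbolic spaces. To our knowledge, the continuity of the density of states for general invariant potentials has not been obtained on a hyperbolic space of any dimension. Our contributions are the following.

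\medskip
\noindent$\bullet$ \textbf{Continuity for all invariant potentials.} Theorem~\ref{main} shows that on $\h$ the measure $\nu$ has no atoms. The potential may be unbounded, and nothing is assumed about its law besides invariance and a uniform local $L^2$ bound.

\medskip
\noindent$\bullet$ \textbf{Uniform bounds and closed manifolds.} For bounded potentials, Theorem~\ref{uniform} gives a modulus of continuity which does not depend on the law. In contrast with \eqref{BKbound}, our modulus is not explicit. A deterministic consequence for closed hyperbolic manifolds is stated in Corollary~\ref{closed}.

\medskip
\noindent$\bullet$ \textbf{A twisting inequality for differential operators.} In place of Thomas' complex quasimomentum we use the holomorphic representation $\rho_j$ of $\mathrm{PSL}_2(\C)$ of dimension $2j+1$. If $\delta$ is the von Neumann dimension of an eigenspace and $\delta_j$ that of its twist by $\rho_j$, we show that
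\begin{equation}\label{two}
(2j+1)\,\delta\le\delta_j\le C\log(2+j),
\end{equation}
so that $\delta=0$. The first inequality is related to a question of L\"uck \cite{Lu}, who asked whether twisting multiplies $L^2$-Betti numbers by the dimension of the representation. For finite matrices over group rings this was proved by Boschheidgen and Jaikin-Zapirain \cite{BJ} for sofic groups, and by Kielak and Sun \cite{KS} for locally indicable groups. Those proofs are algebraic and do not cover differential operators. We deform the twist to the trivial one along the walls of a right-angled tiling, and we then use analytic continuation.

\medskip
\noindent$\bullet$ \textbf{Plan of the paper.} The results are stated in Section~\ref{results}. Section~\ref{twist} contains the twisting inequality. In Section~\ref{proofmain} we obtain the second inequality in \eqref{two} from the Plancherel formula and we prove Theorem~\ref{main}. The remaining statements are proved in Section~\ref{proofuniform}.

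\section{Main results}\label{results}

We write $G=\mathrm{PSL}_2(\C)$, $K=\mathrm{PSU}(2)$ and $\h=G/K$, with curvature $-1$ and base point $o$. An \emph{invariant random potential} is a random real valued element $V$ of $L^2_{\rm loc}(\h)$ such that $V\circ g$ has the same law as $V$ for all $g\in G$, and such that, for some constant $L$, almost surely
\begin{equation}\label{L2}
\sup_{x\in\h}\int_{B(x,1)}V^2\,{\rm d}v\le L^2 .
\end{equation}
Then $V$ is $\Delta$-bounded with relative bound zero, and $H_V=-\Delta+V$ is self-adjoint on $H^2(\h)$. Its \emph{density of states} is the locally finite measure
\begin{equation}\label{dos}
\nu(I)=\frac1{|D|}\,\E\Tr\big(\one_D\,\one_I(H_V)\,\one_D\big).
\end{equation}
Here $D$ is a bounded Borel set of positive volume $|D|$. By invariance, its choice is immaterial.

\begin{thm}\label{main}
Let $V$ be an invariant random potential on $\h$. Then every fixed $\lambda\in\mathbb{R}$ is almost surely not an eigenvalue of $H_V$. Equivalently, the function $\lambda\mapsto\nu((-\infty,\lambda])$ is continuous.
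\end{thm}

\begin{rem}
The theorem applies to potentials generated by an invariant hard-core point process, whatever its correlations, with $L^2$ single-site profile of compact support. It also applies to sums of independent uniformly distributed translates of potentials that are periodic under incommensurable cocompact lattices, the analogue of quasi-periodic potentials. For a single periodic potential all realizations are unitarily equivalent, so in this special case there are no eigenvalues at all.
\end{rem}

For bounded potentials the continuity is uniform with respect to the law.

\begin{thm}\label{uniform}
For all $L,E,\theta>0$ there is $\varepsilon>0$ such that
\[
\nu(I)\le\theta
\]
for every invariant random potential with $|V|\le L$ and every interval $I\subset(-\infty,E]$ of length at most $\varepsilon$.
\end{thm}

The next statement involves no randomness.

\begin{cor}\label{closed}
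For all $L,E,\theta>0$ there are $R,\varepsilon>0$ with the following property. Let $M$ be a closed oriented hyperbolic three-manifold of injectivity radius at least $R$, and let $V$ be any measurable function on $M$ with $|V|\le L$. Then each interval $I\subset(-\infty,E]$ of length at most $\varepsilon$ contains at most $\theta\operatorname{vol}(M)$ eigenvalues of $-\Delta_M+V$, counted with multiplicity.
\end{cor}

In particular, multiplicities in a bounded energy range are $o(\operatorname{vol}(M))$ as the injectivity radius tends to infinity, however the bounded potential is adapted to $M$. Random conformal metrics can be treated as well.

\begin{cor}\label{conformal}
Let $\varphi$ be a random smooth function on $\h$ with $G$-invariant law, whose $C^2$ norm is bounded by a constant. Then every fixed $\lambda$ is almost surely not an eigenvalue of the Laplacian of the metric $e^{2\varphi}g_{\h}$.
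\end{cor}

\noindent\textbf{Open problems related to Theorems \ref{main} and \ref{uniform}.}

\smallskip
-- Theorem~\ref{uniform} is obtained by compactness. We do not know whether a bound of the form \eqref{BKbound} holds on $\h$.

\smallskip
-- Our proof uses that $G$ is a complex group and that $\h$ contains a compact right-angled polyhedron. It does not give the corresponding result in other dimensions.

\section{A twisting inequality for random operators}\label{twist}

\subsection{The setting}
Let $s_1,\dots,s_{12}$ be the reflections in the faces of a regular right-angled dodecahedron in $\h$. We write $i\sim j$ if the faces $i\ne j$ are adjacent. By Poincar\'e's polyhedron theorem these reflections generate a discrete cocompact group with presentation
\[
W=\langle s_1,\dots,s_{12}\mid s_i^2=1,\ \ s_is_j=s_js_i\ \text{ for } i\sim j\rangle .
\]
Denote by $|\gamma|$ the word length, which is comparable to ${\rm d}(o,\gamma o)$ up to an additive constant. Let $\Lambda$ be the kernel of the abelianization $W\to(\mathbb{Z}/2)^{12}$. It is a torsion free cocompact lattice in $G$. We fix a bounded Borel fundamental domain $D$ of $\Lambda$ and define $c(x)\in\Lambda$ by $x\in c(x)D$.

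Let $\Omega$ be the space of realizations of $V$, on which $\Lambda$ acts preserving the probability. Let $\cN_n$ be the algebra of essentially bounded measurable families $A=(A_\omega)_{\omega\in\Omega}$ of operators on $L^2(\h;\C^n)$ that are \emph{covariant}, meaning that $A_{\gamma\omega}$ is the translate of $A_\omega$ by $\gamma$. We put $\cN=\cN_1$, so that $\cN_n=\cN\otimes M_n(\C)$. These are von Neumann algebras, and
\[
\tau(A)=\E\Tr(\one_DA\one_D)
\]
is a faithful normal semifinite trace, see \cite{LPV}. We set $\|A\|_p=\tau(|A|^p)^{1/p}$, and the \emph{dimension} of the range of a projection $p$ is $\tau(p)$. We shall use the following standard facts, see \cite{FK}.

\begin{itemize}
\item[(a)] If a bounded covariant operator $J$ is injective on the range of a projection $p$, then the closure of the range of $Jp$ has dimension $\tau(p)$.
\item[(b)] $\tau(p\wedge q)\ge\tau(p)-\tau(1-q)$. If $Y\ge0$ and $qYq\le bq$, then $\tau(\one_{[0,b]}(Y))\ge\tau(q)$.
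\item[(c)] The $\tau$-measurable operators form an algebra. Given finitely many of them, $U_0,\dots,U_k$, there are projections $e$ with $\tau(1-e)$ arbitrarily small such that all $U_le$ are bounded. If $Ue=0$ for projections with $\tau(1-e)$ arbitrarily small, then $U=0$.
\item[(d)] If $\|1-B\|_2<\infty$, then $\tau(\one_{[0,1/2]}(|B|))<\infty$. Hence $\tau(\one_{[0,s]}(|B|))$ decreases to $\dim\ker B$ as $s\to0^+$.
\end{itemize}

For $T\in\cN$ and $\gamma\in\Lambda$ let $T_\gamma=\sum_{\beta\in\Lambda}\one_{\beta D}T\one_{\beta\gamma D}$. Then
\begin{equation}\label{blocks}
\|T_\gamma\|=\operatorname*{ess\,sup}_\omega\|\one_DT_\omega\one_{\gamma D}\|,\qquad \|T_\gamma\|_2^2=\E\|\one_DT\one_{\gamma D}\|_{HS}^2,
\end{equation}
and $\|T\|_2^2=\sum_\gamma\|T_\gamma\|_2^2$. We call $T$ \emph{$a$-summable} if
\[
\sum_{\gamma\in\Lambda}e^{a|\gamma|}\big(\|T_\gamma\|+\|T_\gamma\|_2\big)<\infty .
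\]
If moreover $\sigma:\Lambda\to\mathrm{GL}_n(\C)$ is a representation with $\|\sigma(\gamma)\|\le e^{a|\gamma|}$, the \emph{twisted operator} is
\[
T^\sigma=\sum_{\gamma\in\Lambda}T_\gamma\otimes\sigma(\gamma)\in\cN_n .
\]
Its integral kernel is $T(x,y)\,\sigma(c(x))^{-1}\sigma(c(y))$. The goal of this section is the following result.

\begin{prop}\label{twisting}
Let $\sigma:W\to\mathrm{GL}_n(\C)$ be any representation. There is $a>0$ such that every $a$-summable $T\in\cN$ satisfies
\[
\dim\ker(1-T^\sigma)\ge n\,\dim\ker(1-T).
\]
\end{prop}

\subsection{Two lemmas}
The first lemma says that a kernel which is present to infinite order at one point of a holomorphic family persists. It rests on the subharmonicity of the logarithm of the determinant, which is due to Brown \cite{Br} in this generality and is also the mechanism of \cite{CS1}.

\begin{lem}\label{continuation}
Let $t\mapsto Z(t)-1\in\cN_n$ be holomorphic in $\{|t|<3\}$ for the norm $\|\cdot\|+\|\cdot\|_1$, and let $d>0$. Assume that for all $d'<d$ and $k\in\mathbb{N}$ there are a constant $C$ and, for small $|t|$, projections $q_t$ with
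\[
\tau(q_t)\ge d',\qquad\|Z(t)q_t\|\le C|t|^k .
\]
Then $\dim\ker Z(1)\ge d$.
\end{lem}

\begin{proof}
Suppose not. By (d) there is $s\in(0,1/2)$ such that $e=\one_{[0,s]}(|Z(1)|)$ has trace less than $d$. Fix $d'<d$ with $\theta:=d'-\tau(e)>0$. For $0<\varepsilon\le1$ set
\[
N(t)=Z(t)^*Z(t)+e+\varepsilon,\qquad Y(t)=\frac{N(t)}{1+\varepsilon},\qquad F(t)=\tau(\log Y(t)).
\]
We have $\|Y(t)-1\|_1\le C_0$ for $|t|\le2$, with $C_0$ independent of $\varepsilon$. Differentiating under the trace gives
\[
\partial_{\bar t}\partial_tF=\tau\Big(N^{-1/2}Z'^*\big(1-ZN^{-1}Z^*\big)Z'N^{-1/2}\Big)\ge0,
\]
because $Z^*Z\le N$. Thus $F$ is subharmonic. From $\log y\le|y-1|$ we get $F\le C_0$ for $|t|\le2$. Since $Y(1)\ge s^2$, and $\log y\ge-|y-1|/s^2$ for $y\ge s^2$, we also get $F(1)\ge-C_0/s^2$.

Now fix $k$, let $r$ be small, and take $\varepsilon=r^{2k}$. For $|t|=r$ the projection $q=q_t\wedge(1-e)$ has trace at least $\theta$, and $qY(t)q\le bq$ with $b=(C^2+1)r^{2k}<1$. By (b),
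\[
F(t)\le C_0+\theta\log b\qquad\text{for }|t|=r .
\]
The maximum principle in the annulus $r\le|t|\le2$ yields
\[
-\frac{C_0}{s^2}\le F(1)\le C_0+\theta\,\frac{\log2}{\log(2/r)}\,\log\big((C^2+1)r^{2k}\big).
\]
As $r\to0^+$ the right hand side tends to $C_0-2k\theta\log2$. This is a contradiction for large $k$.
\end{proof}

We call a tuple $X=(X_1,\dots,X_{12})$ of square matrices \emph{admissible} if $X_iX_j=X_jX_i$ whenever $i\sim j$. For a word $w=i_1\cdots i_k$ in the letters $1,\dots,12$ we put $X_w=X_{i_1}\cdots X_{i_k}$. Two words are \emph{equivalent} if one is obtained from the other by repeatedly exchanging consecutive letters $i\sim j$. For admissible $X$, the matrix $X_w$ depends only on the class of $w$. The next lemma uses a tensor model of the type considered in \cite{CC}, together with the projection lemma of \cite{CP}.

\begin{lem}\label{words}
For every $k$ there is an admissible tuple of skew-Hermitian matrices such that the $X_w$, with $w$ running over the classes of words of length $k$, are linearly independent.
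\end{lem}

\begin{proof}
Let $\pi$ run over the pairs of distinct non-adjacent faces. Every letter belongs to some pair. Denote by $w|_\pi$ the word obtained from $w$ by deleting the letters outside $\pi$.

If $w|_\pi=w'|_\pi$ for all $\pi$, then $w$ and $w'$ are equivalent. Indeed, the first letter $i$ of $w$ occurs in $w'$, and all letters preceding its first occurrence there are adjacent to $i$. We move it to the front, cancel it, and argue by induction.

Let $\mathcal{F}_\pi$ be the Hilbert space having as orthonormal basis the words of length at most $k$ in the letters of $\pi$. For $i\in\pi$, let $C_i$ prefix the letter $i$, and annihilate words of length $k$. Put $Y^\pi_i=C_i+C_i^*$ for $i\in\pi$, and $Y_i^\pi=1$ for $i\notin\pi$. If $u$ is a basis word, then $Y_u^\pi$ maps the empty word to $u$ plus a combination of shorter words. Hence these $Y_u^\pi$ are linearly independent.

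The matrices $X_i=\ii\bigotimes_\pi Y_i^\pi$ are skew-Hermitian. They form an admissible tuple, as no pair $\pi$ contains two adjacent faces. Finally $X_w=\ii^k\bigotimes_\pi Y^\pi_{w|_\pi}$ for words of length $k$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{twisting}}
We proceed in four steps. Set $B=1-T$ and $\delta=\dim\ker B$. We may assume $\delta>0$.

\medskip
\noindent\textbf{Step 1: a deformation along the walls.} For an admissible tuple $X$ and $\gamma=s_{i_1}\cdots s_{i_m}$ define
\[
\sigma_X(\gamma)=e^{\epsilon_1X_{i_1}}\cdots e^{\epsilon_mX_{i_m}},\qquad\epsilon_p=(-1)^{\#\{q<p\,:\,i_q=i_p\}} .
\]
This construction comes from the relation between right-angled Coxeter and Artin groups, see \cite{DJ}. The product is unchanged if we delete a subword $s_is_i$ or exchange consecutive letters $i\sim j$, so it depends only on $\gamma\in W$. In a word representing an element of $\Lambda$ each letter occurs an even number of times. Therefore $\sigma_X$ is a representation of $\Lambda$. With $\|X\|=\max_i\|X_i\|$ we have $\|\sigma_{tX}(\gamma)\|\le e^{|t|\|X\||\gamma|}$.

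The tuple
\[
X_i^\circ=\frac{\pi\ii}2\,\big(1-\sigma(s_i)\big)
\]
is admissible and satisfies $e^{\pm X_i^\circ}=\sigma(s_i)$. Hence $\sigma_{X^\circ}=\sigma$ on $\Lambda$. We take $a=3\|X^\circ\|+1$.

For any admissible $X$ put $T(t)=T^{\sigma_{tX}}$ and $B(t)=1-T(t)$. The map $T(t)$ is holomorphic near $t=0$ for the norm $\|\cdot\|+\|\cdot\|_2$. If $X=X^\circ$, it is holomorphic in $\{|t|<3\}$ and $T(1)=T^\sigma$. Fixing a shortest word for each $\gamma$ and expanding the exponentials, we obtain
\begin{equation}\label{taylor}
B(t)=\sum_{k\ge0}t^kB_k,\qquad B_0=B\otimes1,\qquad B_k=\sum_{|w|=k}B_w\otimes X_w,
\end{equation}
where the operators $B_w\in\cN$ \emph{do not depend on $X$}.

\medskip
\noindent\textbf{Step 2: formal solutions.} Let $P$ and $Q$ be the projections onto $\ker B$ and $\ker B^*$. Since $Q=QT$, we have $\|Q\|_2<\infty$. Let $B^+$ be the Moore--Penrose inverse of $B$. It is $\tau$-measurable by (d), and
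\[
BB^+=1-Q,\qquad PB^+=0 .
\]
We use the same letters for the tensor products of these operators with the identity matrix. Define measurable operators by
\[
U_0=P,\qquad U_k=-B^+\sum_{l=1}^kB_lU_{k-l},\qquad S_k=\sum_{l=0}^kB_lU_{k-l}.
\]
Then $S_0=0$, and for $k\ge1$ we have $PU_k=0$ and $S_k=Q\sum_{l=1}^kB_lU_{k-l}$. In particular $QS_k=S_k$. By \eqref{taylor} and induction,
\begin{equation}\label{universal}
S_k=\sum_{|w|=k}S_w\otimes X_w,
\end{equation}
with measurable operators $S_w$ independent of $X$.

Put $U^{[k]}(t)=\sum_{l\le k}t^lU_l$. If $S_0=\dots=S_{k-1}=0$, and $e$ is a projection such that $U_0e,\dots,U_ke$ are bounded, then
\begin{equation}\label{expansion}
B(t)\,U^{[k]}(t)\,e=t^kS_ke+O(|t|^{k+1})
\end{equation}
in operator norm.

\medskip
\noindent\textbf{Step 3: all the $S_k$ vanish.} A similar use of derivations between kernel and cokernel is made in \cite{ChS,MSW}. Assume first that the $X_i$ are skew-Hermitian. For real $t$, multiplication by $\sigma_{tX}(c(x))$ is a unitary operator $\mathcal U_t$ on $L^2$, and $B(t)=\mathcal U_t^{-1}B_0\,\mathcal U_t$. So the projection $Q_t\in\cN_n$ onto $\ker B(t)^*$ equals $\mathcal U_t^{-1}Q\,\mathcal U_t$. By dominated convergence,
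\[
\|Q_t-Q\|_2^2=\sum_{\gamma\in\Lambda}\|Q_\gamma\|_2^2\,\|\sigma_{tX}(\gamma)-1\|_{HS}^2\longrightarrow0\qquad\text{as }t\to0 .
\]
Suppose that $S_0=\dots=S_{k-1}=0$, and take $e$ as in \eqref{expansion}. Since $Q_tB(t)=0$, formula \eqref{expansion} shows that $\|Q_tS_ke\|\to0$. On the other hand
\[
\|Q_tS_ke-S_ke\|_2=\|(Q_t-Q)S_ke\|_2\to0 .
\]
Hence $S_ke=0$, and $S_k=0$ by (c). By induction, all $S_k$ vanish for skew-Hermitian admissible tuples.

We apply this to the tuple of Lemma~\ref{words}. By \eqref{universal}, the sum of the $S_w$ over each class of words of length $k$ is zero. Using \eqref{universal} again, we conclude that $S_k=0$ for \emph{every} admissible tuple and every $k$.

\medskip
\noindent\textbf{Step 4: conclusion.} Let $X=X^\circ$, and fix $k$ and $\eta>0$. Choose $e$ as in \eqref{expansion} with $\tau(1-e)<\eta$, and put $p=e\wedge P$. By (b), $\tau(p)\ge n\delta-\eta$. Since $PU^{[k]}(t)p=p$, we have $\|U^{[k]}(t)\xi\|\ge\|\xi\|$ for $\xi$ in the range of $p$. Let $q_t$ be the projection onto the range of $U^{[k]}(t)p$. By (a), \eqref{expansion} and Step~3,
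\[
\tau(q_t)\ge n\delta-\eta,\qquad\|B(t)q_t\|\le C|t|^{k+1}.
\]
Finally, set $Z(t)=e^{T(t)}B(t)$. The operator $Z(t)-1$ is given by a power series in $T(t)$ without constant and linear terms. It is thus holomorphic in $\{|t|<3\}$ for the norm $\|\cdot\|+\|\cdot\|_1$. Lemma~\ref{continuation} gives $\dim\ker Z(1)\ge n\delta$, and $\ker Z(1)=\ker(1-T^\sigma)$. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

\subsection{The twisted Laplacian}
Laplacians twisted by non-unitary representations were studied by M\"uller \cite{Mu}. We need the fact that for holomorphic representations of $G$ the twisted Laplacian is a Casimir operator.

Let $p_1,p_2,p_3$ be the Pauli matrices. Let $Y_k$ and $\widetilde Y_k$ be the left invariant vector fields on $G$ generated by $p_k/2$ and $\ii p_k/2$, and put
\[
\cC=\sum_{k=1}^3\big(Y_k+\ii\widetilde Y_k\big)^2 .
\]
This is the antiholomorphic Casimir operator, and it is bi-invariant. It has two further properties.

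\begin{itemize}
\item[(i)] $\cC$ commutes with multiplication by holomorphic functions, because these are annihilated by each $Y_k+\ii\widetilde Y_k$.
\item[(ii)] $\cC=\Delta$ on right $K$-invariant functions. Indeed, $\widetilde Y_k$ annihilates such functions and commutes with $Y_k$, and the curves $t\mapsto g\exp(tp_k/2)o$ are orthogonal unit speed geodesics.
\end{itemize}

We normalize the Haar measure of $G$ so that it projects to the volume of $\h$. For $j\in\mathbb{N}$ let $\rho=\rho_j$ be the irreducible holomorphic representation of $G$ on $\C^{2j+1}$, with a $K$-invariant inner product.

We recall the Plancherel theorem for $G$, see \cite[Chapters II and XI]{Kn}. Let $\pi_{\ell,s}$, with $\ell\in\mathbb{Z}$ and $s>0$, be the principal series representation unitarily induced from the character
\[
\operatorname{diag}\big(e^{(t+\ii\vartheta)/2},e^{-(t+\ii\vartheta)/2}\big)\mapsto e^{\ii(st+\ell\vartheta)} .
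\]
Then $L^2(G)\cong\int^\oplus\mathcal H_\pi\otimes\mathcal H_\pi^*\,{\rm d}\mu(\pi)$, where $\pi=\pi_{\ell,s}$ and ${\rm d}\mu=c_0(\ell^2+s^2)\,{\rm d}s$ for each $\ell$. The restriction of $\pi_{\ell,s}$ to $K$ contains $\rho_j|_K$ exactly once if $|\ell|\le j$, and does not contain it otherwise. On the component $\pi_{\ell,s}$ the operator $\cC$ acts as a scalar $c_\pi=(\ii s\pm\ell)^2-1$, where the sign depends on conventions. In particular
\begin{equation}\label{casimir}
|c_\pi+1|=\ell^2+s^2 .
\end{equation}

Let $\mathcal D_j$ be the Hilbert space of those $\Phi\in L^2(G;\C^{2j+1})$ such that $\Phi(gk)=\rho(k)^{-1}\Phi(g)$ for $k\in K$, and $\cC\Phi\in L^2$ in the sense of distributions. Its squared norm is $\|\Phi\|^2+\|\cC\Phi\|^2$. The point of the next lemma is that the bound is much smaller than the rank $2j+1$.

\begin{lem}\label{bergman}
There is an absolute constant $C$ such that every orthonormal sequence $(\Phi_m)$ in $\mathcal D_j$ satisfies
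\[
\sum_m|\Phi_m(g)|^2\le C\log(2+j)\qquad\text{for a.e. }g\in G .
\]
\end{lem}

\begin{proof}
For $|\ell|\le j$ choose a $K$-equivariant map $\theta_\pi:\mathcal H_\pi\to\C^{2j+1}$ of Hilbert--Schmidt norm one, measurably in $\pi$. By the Plancherel theorem and the multiplicity statement above, each $\Phi\in\mathcal D_j$ corresponds to a field of vectors $h_\pi\in\mathcal H_\pi$ with
\begin{equation}\label{inversion}
\Phi(g)=\int_{|\ell|\le j}\theta_\pi\,\pi(g)^{-1}h_\pi\,{\rm d}\mu(\pi),\qquad\|\Phi\|^2=\int_{|\ell|\le j}\|h_\pi\|^2\,{\rm d}\mu(\pi).
\end{equation}
The function $\cC\Phi$ corresponds to $c_\pi h_\pi$. This is seen by convolving $\Phi$ with test functions, since $\cC$ is bi-invariant. So the squared norm of $\Phi$ in $\mathcal D_j$ is $\int(1+|c_\pi|^2)\|h_\pi\|^2\,{\rm d}\mu$.

By \eqref{casimir}, the quantity $1+|c_\pi|^2$ is bounded below by a constant multiple of $(1+\ell^2+s^2)^2$. Hence
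\[
\beta_j:=\int_{|\ell|\le j}\frac{{\rm d}\mu(\pi)}{1+|c_\pi|^2}\le C\sum_{|\ell|\le j}\int_0^\infty\frac{{\rm d}s}{1+\ell^2+s^2}\le C\log(2+j).
\]
In particular the first integral in \eqref{inversion} converges absolutely and defines a continuous version of $\Phi$. For $\xi\in\C^{2j+1}$, the functional $\Phi\mapsto\langle\Phi(g),\xi\rangle$ on $\mathcal D_j$ has squared norm at most
\[
\int_{|\ell|\le j}\frac{\|\theta_\pi^*\xi\|^2}{1+|c_\pi|^2}\,{\rm d}\mu(\pi).
\]
We apply Bessel's inequality and sum over an orthonormal basis of vectors $\xi$. As $\|\theta_\pi\|_{HS}=1$, this gives $\sum_m|\Phi_m(g)|^2\le\beta_j$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Replacing $V$ by $V-\lambda$, we may assume $\lambda=0$. Let $\delta=\dim\ker H_V=|D|\,\nu(\{0\})$. Since $\tau$ is faithful, it suffices to show that $\delta=0$.

\medskip
\noindent\textbf{Step 1: reduction to a bounded operator.} For $\kappa>1$ the operator $R=(-\Delta-1+\kappa^2)^{-1}$ has the integral kernel
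\[
R(x,y)=\frac{e^{-\kappa\,{\rm d}(x,y)}}{4\pi\sinh{\rm d}(x,y)},
\]
which is locally square integrable. Put $T=(\kappa^2-1-V)R$. Then $R$ maps $\ker(1-T)$ bijectively onto $\ker H_V$, so $\dim\ker(1-T)=\delta$ by (a). By \eqref{L2}, almost surely
\[
\|\one_DT\one_{\gamma D}\|_{HS}+\|\one_DR\one_{\gamma D}\|_{HS}\le C_\kappa\,e^{-\kappa\,{\rm d}(o,\gamma o)}\qquad\text{for all }\gamma\in\Lambda .
\]
In view of \eqref{blocks}, for any given $a$ both $T$ and $R$ are $a$-summable if $\kappa$ is large enough.

\medskip
\noindent\textbf{Step 2: the lower bound.} Fix $j$, and let $\sigma$ be the representation of the full isometry group of $\h$ induced from $\rho=\rho_j$. The full group is generated by $G$ and a reflection, which acts on $G$ by complex conjugation. So the restriction of $\sigma$ to $G$ is equivalent to $\rho\oplus\overline\rho$.

We apply Proposition~\ref{twisting} to $\sigma|_W$, with $\kappa$ large depending on $j$, and obtain
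\[
\dim\ker(1-T^\rho)+\dim\ker(1-T^{\overline\rho})\ge2(2j+1)\delta .
\]
Since $T$ has a real integral kernel, complex conjugation exchanges the two spaces on the left. Therefore
\begin{equation}\label{lower}
\delta_j:=\dim\ker(1-T^\rho)\ge(2j+1)\,\delta .
\end{equation}

\medskip
\noindent\textbf{Step 3: the upper bound.} Fix a realization of $V$, let $f\in\ker(1-T^\rho)$, and put $\phi=R^\rho f\in L^2$. Then $f=(\kappa^2-1-V)\phi$, and hence $V\phi\in L^2$. The function
\[
U(x)=\rho(c(x))\phi(x)=\int_{\h}R(x,y)\,\rho(c(y))f(y)\,{\rm d}v(y)
\]
satisfies, in the sense of distributions,
\[
(-\Delta-1+\kappa^2)U=\rho(c)f=(\kappa^2-1-V)U .
\]
That is, $\Delta U=VU$. Set $\Phi(g)=\rho(g)^{-1}U(go)$. By (i) and (ii),
\begin{equation}\label{equation}
\Phi(gk)=\rho(k)^{-1}\Phi(g),\qquad(\cC\Phi)(g)=V(go)\,\Phi(g).
\end{equation}

Choose a Borel map $x\mapsto g_x\in G$ with $g_xo=x$ and $g_{\gamma x}=\gamma g_x$ for $\gamma\in\Lambda$. The matrix function $b(x)=\rho\big(g_x^{-1}c(x)\big)$ is $\Lambda$-periodic and bounded, with bounded inverse. We have $\Phi(g_x)=b(x)\phi(x)$, so that $\Phi\in\mathcal D_j$.

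Consider now the bounded covariant operator
\[
Jf=\Big(b\,R^\rho f,\ \ b\,\big((\kappa^2-1)R^\rho f-f\big)\Big).
\]
It is injective, and for $f\in\ker(1-T^\rho)$ it gives
\begin{equation}\label{pair}
(Jf)(x)=\big(\Phi(g_x),\,V(x)\Phi(g_x)\big).
\end{equation}
Let $\mathcal G$ be the closure of $J\ker(1-T^\rho)$. By (a), $\dim\mathcal G=\delta_j$. The conditions \eqref{equation} and \eqref{pair} are preserved when both components converge in $L^2$. So every element of $\mathcal G$ has the form \eqref{pair}, for some $\Phi\in\mathcal D_j$ that solves \eqref{equation}, and its $L^2$ norm equals the norm of $\Phi$ in $\mathcal D_j$.

An orthonormal basis of $\mathcal G$ thus gives an orthonormal sequence $(\Phi_m)$ in $\mathcal D_j$. The functions $|\Phi_m|$ are right $K$-invariant. By Lemma~\ref{bergman}, the projection $P_{\mathcal G}$ onto $\mathcal G$ satisfies
\[
\Tr(\one_DP_{\mathcal G}\one_D)=\int_D(1+V^2)\sum_m|\Phi_m(g_x)|^2\,{\rm d}v(x)\le C\log(2+j)\int_D(1+V^2)\,{\rm d}v .
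\]
Taking expectations and using \eqref{L2}, we find
\begin{equation}\label{upper}
\delta_j\le C\log(2+j),
\end{equation}
with $C$ independent of $j$ and $\kappa$.

Inequalities \eqref{lower} and \eqref{upper} are \eqref{two}. Letting $j\to\infty$ we get $\delta=0$. \qed

\section{Uniform bounds: proof of Theorem \ref{uniform} and of the corollaries}\label{proofuniform}

Let $\Omega_L$ be the set of real functions $V\in L^\infty(\h)$ with $|V|\le L$. With the weak$^*$ topology it is compact and metrizable, and $G$ acts on it by homeomorphisms. We denote by $p_t$ and $p_t^V$ the heat kernels of $-\Delta$ and $H_V$, so that $0\le p_t^V\le e^{Lt}p_t$.

\begin{lem}\label{compact}
Let $\nu_k$ be the densities of states of invariant random potentials with values in $\Omega_L$. Then there is another such potential, with density of states $\nu$, such that along a subsequence
\[
\int e^{-t\lambda}\,{\rm d}\nu_k(\lambda)\longrightarrow\int e^{-t\lambda}\,{\rm d}\nu(\lambda)\qquad\text{for all }t>0 .
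\]
\end{lem}

\begin{proof}
Along a subsequence the laws converge weakly to a probability measure on $\Omega_L$, which is again $G$-invariant. By \eqref{dos}, it is enough to show that $V\mapsto\Tr(\one_De^{-tH_V}\one_D)$ is continuous on $\Omega_L$.

Duhamel's expansion expresses this trace as
\[
\sum_{m\ge0}(-1)^m\int_{(\h)^m}V(x_1)\cdots V(x_m)\,\Psi_m(x_1,\dots,x_m)\,{\rm d}v(x_1)\cdots{\rm d}v(x_m),
\]
where $\Psi_m\ge0$ does not depend on $V$ and has integral $|D|\,p_t(o,o)\,t^m/m!$. The series converges uniformly on $\Omega_L$. Each term is continuous, because products of $L^1$ functions of the single variables span a dense subspace of $L^1((\h)^m)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{uniform}.} If the statement fails, there are densities of states $\nu_k$ and intervals $I_k\subset(-\infty,E]$ with $|I_k|\to0$ and $\nu_k(I_k)>\theta$. All the $\nu_k$ are supported in $[-L,\infty)$, so we may assume that $I_k$ tends to a point $\lambda$. By Lemma~\ref{compact} and the continuity theorem for Laplace transforms, a subsequence of $\nu_k$ converges vaguely to a density of states $\nu$. Every compact neighbourhood of $\lambda$ then has $\nu$-measure at least $\theta$. Hence $\nu(\{\lambda\})\ge\theta$, which contradicts Theorem~\ref{main}. \qed

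\medskip
\noindent\textbf{Proof of Corollary \ref{closed}.} Suppose that the statement fails. Then there are manifolds $M_k=\Gamma_k\backslash\h$ with injectivity radius tending to infinity, potentials $|V_k|\le L$, and intervals $I_k$ tending to a point $\lambda$, such that $\widetilde\nu_k(I_k)>\theta$. Here $\widetilde\nu_k$ is the eigenvalue counting measure of $-\Delta_{M_k}+V_k$ divided by $\operatorname{vol}(M_k)$.

Lift $V_k$ to $\h$, and let $g$ be distributed according to the invariant probability measure on $G/\Gamma_k$. Then $V_k\circ g^{-1}$ is an invariant random potential. Let $\nu_k$ be its density of states. We have
\[
\int e^{-t\lambda'}\,{\rm d}\widetilde\nu_k(\lambda')=\frac1{\operatorname{vol}(M_k)}\int_{M_k}\sum_{\gamma\in\Gamma_k}p_t^{V_k}(x,\gamma x)\,{\rm d}v(x).
\]
The term $\gamma=1$ gives the Laplace transform of $\nu_k$. The other terms contribute at most $e^{Lt}\sup_x\sum_{\gamma\ne1}p_t(x,\gamma x)$. This tends to zero, because $p_t$ has Gaussian decay and the mutual distances between orbit points tend to infinity.

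By Lemma~\ref{compact}, a subsequence of $\widetilde\nu_k$ therefore converges vaguely to the density of states $\nu$ of an invariant random potential. As above $\nu(\{\lambda\})\ge\theta$, which contradicts Theorem~\ref{main}. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{conformal}.} Put $\psi=e^{\varphi/2}$. The Laplacian of $e^{2\varphi}g_{\h}$ is $u\mapsto\psi^{-6}\operatorname{div}(\psi^2\nabla u)$. If $u$ is an $L^2$ eigenfunction with eigenvalue $\lambda$, then $v=\psi u$ belongs to $L^2(\h)$ and solves
\[
-\Delta v+\Big(\frac{\Delta\psi}{\psi}-\lambda\psi^4\Big)v=0 .
\]
The expression in brackets is a bounded invariant random potential, so $v\in H^2(\h)$. By Theorem~\ref{main}, almost surely the only such solution is $v=0$. \qed

\end{document}
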